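\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\im}{\mathsf{i}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}

\title[Taylor coefficients of modular forms]{A Skolem--Mahler--Lech type theorem for Taylor coefficients of modular forms}
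\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which Taylor coefficients of a modular form at a point of the upper half-plane can vanish. For a Hecke eigenform of any positive integer weight and any level, and for any CM point, we prove that only finitely many coefficients vanish, apart from full residue classes modulo $2$, $4$ or $6$. For an arbitrary non-zero form with algebraic Fourier coefficients we prove finiteness at every point with transcendental $j$--invariant. At every point without exception, the number of zeros up to $X$ outside such residue classes is $O(\log^*X)$, where $\log^*$ is the iterated logarithm. The proofs combine Skolem's $p$--adic method with Ratner's theorem for real Lie groups.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\HH$ denote the upper half-plane and let $f\neq0$ be a holomorphic modular form of integer weight $k\ge1$ on a congruence subgroup. Around every point $\tau\in\HH$ the form $f$ has a canonical expansion
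\[
(1-w)^{-k}f\left(\frac{\tau-\bar\tau w}{1-w}\right)=\sum_{n\ge0}c_n(f,\tau)\,\frac{(-4\pi y w)^n}{n!},\qquad y=\mathrm{Im}\,\tau,\quad |w|<1 .
\]
The numbers $c_n(f,\tau)$ are called the \emph{Taylor coefficients} of $f$ at $\tau$. At a point of complex multiplication (CM point for short) they are closely tied to central values of $L$--functions, see \cite{RVZ,BDP}. Our subject is the set
\[
\cZ(f,\tau):=\{n\ge0\mid c_n(f,\tau)=0\},
\]
which is the common ground of two problems.

\subsection*{Lehmer's problem at an interior point}
Lehmer asked whether a Fourier coefficient of the discriminant form $\Delta$ can vanish. O'Sullivan and Risager \cite{OR} took up the same question for Taylor coefficients. They settled it for $\Delta$ at CM points of small discriminant, and showed that at a generic point no coefficient vanishes. The method at CM points is to find a prime modulo which the normalized coefficients are periodic and avoid zero; see also \cite{LS,GMR} for such periodicity. This requires a successful computation for each pair $(f,\tau)$, and nothing guarantees that a suitable prime exists.

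\subsection*{Zeros of recurrent sequences}
By the theorem of Skolem, Mahler and Lech \cite{L}, the zero set of a linear recurrent sequence is the union of a finite set and finitely many arithmetic progressions. The Taylor coefficients of $f$ are governed by a non-linear differential equation. For such equations the conclusion fails in general, as the series $\sum_n w^{n^2}$ shows. One may still ask whether it holds for $\cZ(f,\tau)$, and which progressions can occur.

\medskip
\noindent{\bf In this paper}
we answer the last question for all Hecke eigenforms at all CM points, and so solve the first problem for them up to finitely many indices. Assume that $f$ has algebraic Fourier coefficients. Let $m(\tau)\in\{2,4,6\}$ be the number of roots of unity in $\QQ(\tau)$ if $\tau$ is a CM point, and let $m(\tau)=1$ otherwise. Remove from $\cZ(f,\tau)$ the full residue classes modulo $m(\tau)$ that it contains, and call the rest $\cS(f,\tau)$.

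We prove in Theorem~\ref{thm: main} that $\cS(f,\tau)$ is \emph{finite} if $f$ is an eigenform and $\tau$ is a CM point. There is no condition relating the level of $f$ to the discriminant of $\tau$. The set is also finite, for every $f$, if $j(\tau)$ is transcendental. For every $f$ and every $\tau$ we get
\[
\#\{n\in\cS(f,\tau)\mid n\le X\}=O(\log^*X),
\]
where $\log^*X$ is the number of times one has to take the logarithm of $X$ to reach a number at most $1$.

We do not prove finiteness in two cases, where only the last bound is obtained. One is a general linear combination of eigenforms at a CM point. The other concerns the non-CM points that are arithmetic in the sense of Definition~\ref{def: arithmetic}; we know of no such point.

The closest earlier results concern sums of the coefficients of an eigenform over a Galois orbit of CM points, weighted by a character. Such sums are governed by $L$--values. Their non-vanishing for almost all $n$ goes back to Greenberg \cite{Gr} for Hecke $L$--series, and follows in further cases from the non-triviality of anticyclotomic $p$--adic $L$--functions \cite{Hi,Hs}. Non-vanishing of the character sums does not by itself exclude cancellation at an individual point or between different eigenforms, and it says nothing about non-CM points.

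Several ideas of the proof are borrowed. The plan of excluding progressions by an archimedean argument and then using $p$--adic analyticity is Greenberg's. The interpolation rests on the theory of Katz \cite{K}, applied to Taylor coefficients at CM points in \cite{DG,BDP}. Tower-like gaps were deduced from approximate interpolation in a dynamical setting in \cite{BGKT}. Ratner's theorems entered this circle of questions, in their $p$--adic form, with Vatsal \cite{V} and Cornut \cite{C}. We apply the real version to rotations of finite order around $\tau$. This replaces both the mean value estimates of \cite{Gr} and the linear independence theorem of \cite{Hi}, and needs neither Hecke operators nor complex multiplication.

\subsection*{Organization of the paper}
Section~\ref{section: Taylor} collects the basic formulae and states the main theorem. In Section~\ref{section: Ratner} we determine which progressions can consist of zeros. Section~\ref{section: p-adic} approximates the Taylor coefficients by a $p$--adic analytic sequence. The main theorem is proved in Section~\ref{section: arithmetic} for arithmetic points and in Section~\ref{section: non-arithmetic} for all other points. Appendix~\ref{section: appendix} contains a lemma on Laguerre polynomials.

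\section{Taylor coefficients of modular forms}\label{section: Taylor}

By a \emph{modular form} we mean a holomorphic modular form of positive integer weight on some congruence subgroup of $\SL_2(\ZZ)$. We call it \emph{algebraic} if its Fourier coefficients lie in $\Qbar\subset\CC$. For $f$ of weight $k$ and $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\RR)$ we write $(f|g)(z)=(cz+d)^{-k}f(gz)$.

Call $g$ \emph{rational} if it is a real multiple of a matrix with rational entries. The rational elements form the commensurator of $\SL_2(\ZZ)$. If $g$ is rational, then $f|g$ is a modular form, and it is algebraic if $f$ is. The Fourier coefficients of an algebraic form lie in one number field and have bounded denominators. For these facts on modular forms see \cite[Chapters~3 and~6]{Sh}.

\subsection{Three kinds of derivatives}
Fix the weight $k$ and put
\[
B_j(n):=n(n-1)\cdots(n-j+1)\binom{k+n-1}{j},\qquad j\ge0 .
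\]
For a sequence $b=(b_n)_{n\ge0}$ and a parameter $U$ define a new sequence by
\[
(\Phi_Ub)_n:=\sum_{j=0}^nB_j(n)\,U^j\,b_{n-j}.
\]
This operation multiplies the series $\sum_n b_nX^n/\big(n!\,k(k+1)\cdots(k+n-1)\big)$ by $e^{UX}$. Hence $\Phi_U\Phi_V=\Phi_{U+V}$.

Let $D=q\,d/dq$ with $q=e^{2\pi\im z}$, and let $\partial$ be the Maass--Shimura operator, equal to $D-\ell/(4\pi y)$ in weight $\ell$. By \cite[Section~5]{Z} we have
\begin{equation}\label{eq: Maass}
c_n(f,\tau)=\partial^nf(\tau),\qquad (\partial^nf)_n=\Phi_{-1/(4\pi y)}(D^nf)_n,\qquad \partial^n(f|g)=(\partial^nf)|g,
\end{equation}
where $g\in\SL_2(\RR)$ acts on $\partial^nf$ in weight $k+2n$.

Put $P:=E_2/12$ and $P^*:=P-1/(4\pi y)$. The function $P^*$ transforms with weight $2$ under $\SL_2(\ZZ)$. The modified Serre derivatives $f^{[n]}$ are defined by
\begin{equation}\label{eq: Serre}
(f^{[n]})_n:=\Phi_{-P}(D^nf)_n=\Phi_{-P^*}(\partial^nf)_n .
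\end{equation}
The second expression gives $(f|\delta)^{[n]}=f^{[n]}|\delta$ for $\delta\in\SL_2(\ZZ)$. Together with the first one it shows that $f^{[n]}$ is a modular form of weight $k+2n$ on the same group as $f$, algebraic if $f$ is.

\subsection{Arithmetic points}\label{ss: arithmetic}

\begin{definition}\label{def: arithmetic}
A point $\tau\in\HH$ is \emph{arithmetic} if there is $\Omega\in\CC^*$ such that
\[
E_4(\tau)/\Omega^4,\qquad E_6(\tau)/\Omega^6,\qquad P^*(\tau)/\Omega^2
\]
are algebraic numbers.
\end{definition}

All CM points are arithmetic, see \cite[Section~6]{Z}. A point with transcendental $j(\tau)$ is not.

If the first two of these numbers are algebraic, then so is $h(\tau)/\Omega^\ell$ for every algebraic form $h$ of weight $\ell$. Therefore, for an arithmetic point and an algebraic form $f$, the \emph{normalized coefficients}
\[
\gamma_n(f,\tau):=c_n(f,\tau)/\Omega^{k+2n}
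\]
are algebraic by \eqref{eq: Serre}. Moreover $\tau/N$ is arithmetic with the same $\Omega$ for every integer $N\ge1$. Indeed, $E_4(z/N)$, $E_6(z/N)$ and $P^*(z/N)-NP^*(z)$ are algebraic modular forms.

\subsection{Trivial zeros}\label{ss: trivial}
Fix any $\tau\in\HH$ and write $m=m(\tau)$. For $|u|=1$ let $R_u\in\SL_2(\RR)$ be the matrix that multiplies the column vector $(\tau,1)^t$ by $u$. It fixes $\tau$, and \eqref{eq: Maass} gives
\begin{equation}\label{eq: rotation}
c_n(f|R_u,\tau)=u^{-k-2n}c_n(f,\tau).
\end{equation}
For $M\ge1$ and $r\in\ZZ$ consider the holomorphic function
\begin{equation}\label{eq: projection}
f_{r,M}:=\frac1{2M}\sum_{u^{2M}=1}u^{k+2r}\,f|R_u .
\end{equation}
Its $n$--th Taylor coefficient at $\tau$ is $c_n(f,\tau)$ if $n\equiv r\bmod M$, and zero otherwise. So the class $r\bmod M$ lies in $\cZ(f,\tau)$ exactly when $f_{r,M}=0$.

\begin{lemma}\label{lemma: rational rotations}
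For a root of unity $u$, the matrix $R_u$ is rational if and only if $u^{2m}=1$.
\end{lemma}

\begin{proof}
The matrix $R_u$ is rational if and only if multiplication by some non-zero real multiple of $u$ preserves $\QQ+\QQ\tau$. For a non-CM point this means $u=\pm1$. For a CM point with $K=\QQ(\tau)$ it means $u\in\RR^*K^*$. By Hilbert's Theorem~90 this is equivalent to $u/\bar u=u^2\in K$.
\end{proof}

In particular $f_{r,m}$ is a modular form, and it is algebraic if $f$ is.

\begin{definition}
An index $n\in\cZ(f,\tau)$ is a \emph{trivial zero} if $f_{n,m}=0$, and a \emph{sporadic zero} otherwise. The set of sporadic zeros is denoted by $\cS(f,\tau)$.
\end{definition}

\subsection{The main theorem}
We use the word eigenform in a wide sense.

\begin{definition}\label{def: eigenform}
A form $f$ on $\Gamma_1(N)$ is an \emph{eigenform} if there is a number field $L$ such that $f$ is an eigenvector of $T_p$ for all but finitely many primes $p$ that split completely in $L$.
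\end{definition}

This includes newforms and all linear combinations of the oldforms and twists of one newform. It includes all linear combinations of Eisenstein series of weight $k$, on which $T_p$ acts by $1+p^{k-1}$ for $p\equiv1\bmod N$. By the theorem of Deligne and Serre \cite{DS} it also includes every form of weight one on $\Gamma_1(N)$.

\begin{theorem}\label{thm: main}
Let $f\neq0$ be an algebraic modular form and let $\tau\in\HH$.
\begin{itemize}
\item[(i)] If $f$ is an eigenform and $\tau$ is a CM point, then $\cS(f,\tau)$ is finite.
\item[(ii)] If $\tau$ is not arithmetic, then $\cZ(f,\tau)$ is finite.
\item[(iii)] In all cases there is $\varepsilon>0$ such that $\cS(f,\tau)$ is a finite union of finite or infinite sequences $n_1<n_2<\cdots$ with $n_{i+1}\ge e^{\varepsilon n_i}$. Hence it has $O(\log^*X)$ elements up to $X$.
\end{itemize}
The constants depend on $f$ and $\tau$.
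\end{theorem}

\begin{corollary}
Let $f$ be a normalized Hecke eigenform on $\SL_2(\ZZ)$, and let $\tau$ be a CM point outside $\QQ(\im)$ and $\QQ(\sqrt{-3})$. Then all but finitely many Taylor coefficients of $f$ at $\tau$ are non-zero.
\end{corollary}

\begin{proof}
We have $m=2$, and we must exclude trivial zeros. If $f_{r,2}=0$, then $y^{k/2}|f|$ is invariant under $R_{\im}$ as well as $\SL_2(\ZZ)$. Here $R_{\im}\notin\SL_2(\ZZ)$, because $\tau$ is not an elliptic point. As $\SL_2(\ZZ)$ is a maximal discrete subgroup and is Zariski dense, these generate a dense subgroup of $\SL_2(\RR)$. Then $y^{k/2}|f|$ is constant, which contradicts the Fourier expansion.
\end{proof}

\section{Progressions of zeros via Ratner's theorem}\label{section: Ratner}

The goal of this section is the following statement. It holds for any modular form $f$ and any $\tau\in\HH$.

\begin{theorem}\label{thm: progressions}
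Let $M$ be a multiple of $m=m(\tau)$. If $f_{r,M}=0$, then $f_{r,m}=0$.
\end{theorem}

\subsection{Incommensurable lattices}
We use Ratner's orbit closure theorem \cite{R} in the following form. Let $\Lambda$ be a lattice in a connected Lie group $\mathbf G$, and let $U$ be a connected subgroup generated by one-parameter unipotent subgroups. Then the closure of $\Lambda U$ is $\Lambda H$, where $H\supset U$ is a closed connected subgroup and $\Lambda\cap H$ is a lattice in $H$.

\begin{lemma}\label{lemma: independence}
Let $\Gamma_1,\dots,\Gamma_s$ be pairwise incommensurable lattices in $G=\SL_2(\RR)$. Let $h_i$ be a holomorphic function on $\HH$ that is invariant under $\Gamma_i$ in weight $k\ge1$. If $h_1+\dots+h_s=0$, then all $h_i$ vanish.
\end{lemma}

\begin{proof}
Apply Ratner's theorem to $\mathbf G=G^s$, $\Lambda=\prod\Gamma_i$ and the diagonal subgroup $U$. The Lie algebra of $H$ is an $\mathfrak{sl}_2$--submodule of $\mathfrak{sl}_2\otimes\RR^s$, so it equals $\mathfrak{sl}_2\otimes A$ for a subspace $A\subset\RR^s$. Since it is closed under brackets and contains the diagonal, $A$ is a unital subalgebra.

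If $A\neq\RR^s$, then two coordinates $i\neq j$ agree on $A$, and so $g_i=g_j$ on $H$. The $i$--th projection $H\to G$ is onto and maps $\Lambda\cap H$ into $\Gamma_i\cap\Gamma_j$. Then $(\Gamma_i\cap\Gamma_j)\backslash G$ carries a finite invariant measure, and $\Gamma_i$, $\Gamma_j$ are commensurable. This is excluded. Hence $H=G^s$, and the diagonal is dense in $\prod\Gamma_i\backslash G$.

The function $F_i(g):=(h_i|g)(\im)$ is continuous on $\Gamma_i\backslash G$, and $\sum_iF_i(g)=0$. By density $\sum_iF_i(g_i)=0$ for all $g_1,\dots,g_s$. So each $F_i$ is constant. It transforms under right multiplication by $\mathrm{SO}(2)$ through a non-trivial character, and is therefore zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: progressions}}
Let $h=f_{r,m}$, a modular form on some congruence subgroup $\Gamma$. Comparing Taylor coefficients we get $f_{r,M}=h_{r,M}$, and by \eqref{eq: rotation} we get $u^{k+2r}h|R_u=h$ whenever $u^{2m}=1$. Thus \eqref{eq: projection} becomes
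\[
f_{r,M}=\frac mM\sum_{u\in\mu_{2M}/\mu_{2m}}u^{k+2r}\,h|R_u .
\]
The summand indexed by $u$ is invariant under $R_u^{-1}\Gamma R_u$. These lattices are pairwise incommensurable by Lemma~\ref{lemma: rational rotations}. If the sum is zero, Lemma~\ref{lemma: independence} gives $h=0$. \qed

\section{Interpolation via $p$--adic modular forms}\label{section: p-adic}

In this section $p\ge5$ is a prime and $|\cdot|$ is the absolute value of $\CC_p$, with $|p|=p^{-1}$.

\subsection{Analytic sequences}\label{ss: analytic}
Let $\CC_p\langle z\rangle$ be the ring of power series whose coefficients tend to zero. It is complete for the Gauss norm, the maximum of the absolute values of the coefficients.

\begin{definition}
A sequence $(b_n)_{n\ge0}$ in $\CC_p$ is \emph{analytic} if there are $M\ge1$ and $A_0,\dots,A_{M-1}\in\CC_p\langle z\rangle$ such that $b_{r+Mz}=A_r(z)$ for all $0\le r<M$ and all integers $z\ge0$.
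\end{definition}

The modulus $M$ may be replaced by any multiple. Sums and products of analytic sequences are analytic. We need three more standard facts.
\begin{itemize}
\item[(A1)] If $|\lambda|=1$, then $(\lambda^n)$ is analytic. Indeed, $|\lambda^M-1|\le|p|$ for some $M$, and the series $\sum_l\binom zl(\lambda^M-1)^l$ converges in the Gauss norm.
\item[(A2)] An analytic sequence that tends to zero along a residue class vanishes on that class. After enlarging $M$, this follows from $A_r(z)=\lim_aA_r(z+p^a)$.
\item[(A3)] For $0\neq A\in\CC_p\langle z\rangle$ there are $c>0$, $d\ge0$ and $\alpha_1,\dots,\alpha_d\in\CC_p$ with $|A(z)|=c\prod_i|z-\alpha_i|$ for all $|z|\le1$. This is the Weierstrass preparation theorem.
\end{itemize}

\begin{lemma}\label{lemma: transform}
Let $p\mid M$ and $|u|\le1$. Let $(b_i)_{i\in\ZZ}$ be such that, for each $i\in\ZZ$, the function $z\mapsto b_{i+Mz}$ on the integers $z\ge0$ is given by an element of $\CC_p\langle z\rangle$ of Gauss norm at most $1$. Then the sequence $\Phi_u(b_n)_{n\ge0}$ is analytic.
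\end{lemma}

\begin{proof}
Since $B_j(n)=0$ for integers $0\le n<j$, the term of index $r+Mz$ is
\[
\sum_{j\ge0}B_j(r+Mz)\,u^j\,b_{r-j+Mz}.
\]
The polynomial $j!\,B_j(r+Mz)$ is a product of two runs of $j$ consecutive linear factors. In each run at least $\lfloor j/p\rfloor$ factors lie in $p\ZZ[z]$. So the Gauss norm of $B_j(r+Mz)$ is at most $p^{j/(p-1)-2\lfloor j/p\rfloor}$. This tends to zero, and the sum converges in $\CC_p\langle z\rangle$.
\end{proof}

\subsection{The ring of Katz}
Let $N\ge5$ be prime to $p$ and let $\cO$ be the ring of integers of a finite extension of $\QQ_p$ in $\CC_p$. Let $\bV$ be the ring of generalized $p$--adic modular functions of level $\Gamma_1(N)$ over $\cO$. Its elements can be evaluated at triples $x=(E,\alpha,\varphi)$. Here $E$ is an elliptic curve over $\cO_{\CC_p}$ with ordinary reduction, $\alpha\colon\mu_N\hookrightarrow E$, and $\varphi\colon\hat E\cong\hat{\mathbb G}_m$. Denote by $\omega_\varphi$ the pullback of the standard invariant differential of $\hat{\mathbb G}_m$, and by $C_a=\hat E[p^a]$ the canonical subgroup of order $p^a$.

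We use the following facts, see \cite[Chapter~V]{K} and \cite[Chapter~I]{Go}.
\begin{itemize}
\item[(K1)] The ring $\bV$ is $p$--adically complete, and the $q$--expansion map $\bV\to\cO[[q]]$ is injective with torsion-free cokernel. Hence $|F(x)|\le\sup_l|a_l|$ for every $F=\sum a_lq^l\in\bV[1/p]$ and every $x$.
\item[(K2)] A modular form $h$ on $\Gamma_1(N)\cap\Gamma_0(p^2)$ with coefficients in $\cO$ defines an element of $\bV$ with the same $q$--expansion. Its value at $x$ is the classical value $h(E,\alpha,C_2,\omega_\varphi)$.
\item[(K3)] The series $P$ is the $q$--expansion of an element of $\bV$.
\end{itemize}

\subsection{Approximate interpolation}
Let $\tau$ be an arithmetic point. Call an embedding $\Qbar\hookrightarrow\CC_p$ \emph{ordinary} if the elliptic curve with invariant $j(\tau)$ has good ordinary reduction with respect to it. Ordinary embeddings exist for infinitely many $p$. In the CM case this is Deuring's criterion: every embedding is ordinary when $p$ splits in $\QQ(\tau)$. In the non-CM case it is a theorem of Serre \cite{Se}.

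For $f=\sum a_lq^l$ on $\Gamma_1(N)$ put
\[
f^\flat:=\sum_{p\nmid l}a_lq^l .
\]
This is a modular form on $\Gamma_1(N)\cap\Gamma_0(p^2)$.

\begin{proposition}\label{prop: interpolation}
Let $f\neq0$ be an algebraic form of weight $k$. For every sufficiently large $p$ and every ordinary embedding $\Qbar\hookrightarrow\CC_p$ there is an algebraic form $\tilde f\neq0$ of weight $k$ with the following properties.
\begin{itemize}
\item[(i)] The sequence $\gamma_n(\tilde f,\tau)$ is analytic.
\item[(ii)] $|\gamma_n(f,\tau)-\gamma_n(\tilde f,\tau)|\le p^{-\lfloor n/p\rfloor}$ for all $n\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $f$ is a form on $\Gamma_1(N)$ with $N\ge5$. Consider the triple
\[
(E,\alpha,\omega)=\big(\CC/(\ZZ+\ZZ\tau),\ e^{2\pi\im/N}\mapsto1/N,\ 2\pi\im\,\Omega\,dz\big).
\]
A form $h$ of weight $\ell$ takes the value $h(\tau)/\Omega^\ell$ on it, so the triple is defined over $\Qbar$. Put $t=P^*(\tau)/\Omega^2$.

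Take $p>6N$ so large that, under every embedding into $\CC_p$, the pair $(E,\omega)$ has good reduction and $t$ and all $a_l$ are integral. We also require $f^\flat\neq0$, which holds for large $p$ because $f$ is not constant. Fix an ordinary embedding, a ring $\cO$ containing the $a_l$, and a trivialization $\varphi$. Then $\omega_\varphi=\lambda\omega$ with $|\lambda|=1$. Let $x=(E,\alpha,\varphi)$.

The group $\Gamma_1(N)$ acts transitively on the cyclic subgroups of order $p^2$. So there is $\delta\in\Gamma_1(N)$ such that, for $\tau'=\delta\tau$,
\begin{equation}\label{eq: canonical}
(E,\alpha,C_2)\cong\big(\CC/(\ZZ+\ZZ\tau'),\ 1/N,\ \langle1/p^2\rangle\big).
\end{equation}
We set $\tilde f:=f^\flat|\delta$.

Let $h$ be either $f$ or $f^\flat$. By \eqref{eq: Serre} and (K1)--(K3), all $h^{[n]}$ and all $D^nh$ lie in $\bV$, and
\[
h^{[n]}(x)=(\lambda\Omega)^{-k-2n}\,(h|\delta)^{[n]}(\tau).
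\]
Here and below a complex value divided by the appropriate power of $\Omega$ is an algebraic number, which we view in $\CC_p$. Apply $\Phi_{\lambda^{-2}t}$ to both sides. By \eqref{eq: Serre} the right side becomes $\lambda^{-k-2n}\gamma_n(h|\delta,\tau)$. On the left write $\Phi_{\lambda^{-2}t}=\Phi_u\Phi_{P(x)}$, where $u=\lambda^{-2}t-P(x)$ satisfies $|u|\le1$. We obtain
\begin{equation}\label{eq: key}
\lambda^{-k-2n}\gamma_n(h|\delta,\tau)=\sum_{j=0}^nB_j(n)\,u^j\,(D^{n-j}h)(x).
\end{equation}

We prove (ii). Note that $f|\delta=f$. By (K1) we have $|D^i(f-f^\flat)(x)|\le p^{-i}$. The integer $B_j(n)$ is divisible by $j!$. So \eqref{eq: key} bounds the difference in (ii) by
\[
\max_{0\le j\le n}p^{-(n-j)-\lfloor j/p\rfloor}\le p^{-\lfloor n/p\rfloor}.
\]

We prove (i). For every $i\in\ZZ$ the series $D^if^\flat:=\sum_{p\nmid l}l^ia_lq^l$ lies in $\bV$, since it is the uniform limit of $D^{i+(p-1)p^a}f^\flat$ as $a\to\infty$. Let $b_i=(D^if^\flat)(x)$ and $M=p(p-1)$. For integers $z\ge0$ we have
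\[
b_{i+Mz}=\sum_{s\ge0}\binom zs\big((D^M-1)^sD^if^\flat\big)(x).
\]
As $l^M\equiv1\bmod p$ for $p\nmid l$, (K1) shows that the $s$--th term has Gauss norm at most $|p^s/s!|$. This is at most $1$ and tends to zero. So Lemma~\ref{lemma: transform} applies, and (i) follows from \eqref{eq: key} and (A1).

Finally let $f$ be a form on $\Gamma(N)$ with $N\ge5$. Then $g(z)=f(Nz)$ is a form on $\Gamma_1(N^2)$, and $\gamma_n(g,\tau/N)=N^n\gamma_n(f,\tau)$. The point $\tau/N$ is arithmetic and has the same ordinary embeddings. Apply the case just proved to $(g,\tau/N)$ and put $\tilde f(z)=\tilde g(z/N)$. By (A1) this form has both properties.
\end{proof}

\section{Sporadic zeros at arithmetic points}\label{section: arithmetic}

Let $\tau$ be arithmetic and let $f\neq0$ be algebraic. Fix a class $r\bmod m$ with $h:=f_{r,m}\neq0$. It is enough to study the zeros in this class. Choose a large prime $p$ and an ordinary embedding such that Proposition~\ref{prop: interpolation} applies to both $f$ and $h$. We drop $\tau$ from the notation $\gamma_n$.

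\subsection{Non-vanishing of the analytic functions}
Let $M$ be a multiple of $m$ such that
\[
\gamma_{\rho+Mz}(\tilde f)=A_\rho(z),\qquad A_\rho\in\CC_p\langle z\rangle,\quad 0\le\rho<M .
\]

\begin{lemma}\label{lemma: nonzero}
If $\rho\equiv r\bmod m$, then $A_\rho\neq0$.
\end{lemma}

\begin{proof}
We have $\gamma_n(h)=\gamma_n(f)$ on the class $r\bmod m$, and $\gamma_n(h)=0$ off it. By Proposition~\ref{prop: interpolation} and (A2), the same two statements hold for $\tilde h$ and $\tilde f$. The second of them says that $\tilde h_{r,m}=\tilde h$, which is a non-zero modular form. Theorem~\ref{thm: progressions} gives $\tilde h_{\rho,M}\neq0$. So $\gamma_n(\tilde f)=\gamma_n(\tilde h)\neq0$ for some $n\equiv\rho\bmod M$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main} (i)}
Let $f$ be an eigenform on $\Gamma_1(N)$, where we may assume $N\ge5$. Let $K=\QQ(\tau)$, and let $c$ be the conductor of the order $\End(E)$. Choose the large prime $p$ above so that it splits completely both in the field $L$ of Definition~\ref{def: eigenform} and in the ray class field of $K$ modulo $Nc$. Every embedding is then ordinary, and
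\[
p=\pi\bar\pi,\qquad \pi\in\End(E),\qquad \pi\equiv\bar\pi\equiv1\bmod N\End(E).
\]
In particular $p\equiv1\bmod N$. If $T_pf=\theta f$, then
\begin{equation}\label{eq: depletion}
f^\flat(z)=f(z)-\theta f(pz)+p^{k-1}f(p^2z).
\end{equation}

Exactly one of $\pi,\bar\pi$ acts on the Lie algebra of $E$ by a $p$--adic unit, say $\bar\pi$. It is an automorphism of $\hat E$, so $C_a\subset\ker\pi^a$. Both groups have order $p^a$, hence they are equal. Since $\pi$ is the identity on $E[N]$, the map $\pi^a$ identifies $E/C_a$, with the induced level structure, with $(E,\alpha)$.

On the other hand, by \eqref{eq: canonical} this quotient is
\[
\big(\CC/(\ZZ+\ZZ p^a\tau'),\ p^a/N\big)=\big(\CC/(\ZZ+\ZZ p^a\tau'),\ 1/N\big),\qquad a=0,1,2 .
\]
So the three points $\tau'$, $p\tau'$ and $p^2\tau'$ lie in the orbit $\Gamma_1(N)\tau$.

Suppose that $c_n(f,\tau)=0$. By \eqref{eq: Maass}, $\partial^nf$ vanishes at these three points. Then \eqref{eq: depletion} gives $\partial^nf^\flat(\tau')=0$, that is, $c_n(\tilde f,\tau)=0$. If $n=\rho+Mz$ lies in the class $r\bmod m$, then $z$ is a root of $A_\rho$. By Lemma~\ref{lemma: nonzero} and (A3) there are only finitely many such roots. \qed

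\subsection{Proof of Theorem~\ref{thm: main} (iii) for arithmetic points}
Fix $\rho\equiv r\bmod m$. By Lemma~\ref{lemma: nonzero} and (A3) we can write $|A_\rho(z)|=c\prod_{i=1}^d|z-\alpha_i|$. If $n=\rho+Mz$ lies in $\cZ(f,\tau)$, then Proposition~\ref{prop: interpolation} gives
\[
c\prod_{i=1}^d|z-\alpha_i|\le p^{1-n/p}.
\]
For $d=0$ this leaves finitely many $n$. For $d\ge1$ we assign to $n$ an index $i$ with
\[
|z-\alpha_i|\le C\,p^{-n/(pd)},\qquad C:=(p/c)^{1/d}.
\]
Let $n<n'$ be two zeros with the same $\rho$ and the same $i$. The ultrametric inequality gives $|z'-z|\le Cp^{-n/(pd)}$. A positive integer is at least the inverse of its $p$--adic absolute value, so
\[
n'\ge z'-z\ge C^{-1}p^{n/(pd)} .
\]
There are finitely many pairs $(\rho,i)$. After splitting off finitely many small zeros as one-term sequences, we obtain the stated decomposition.

For a sequence with $n_{i+1}\ge e^{\varepsilon n_i}$ we have $n_{i+2}\ge e^{n_i}$ once $n_i$ is large. This gives the bound $O(\log^*X)$. \qed

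\begin{remark}
The proof shows that $\cS(f,\tau)$ can be infinite only if, for every prime $p$ allowed above, one of the series $A_\rho$ has a root that is exponentially well approximable by integers. We are not able to exclude this for general $f$.
\end{remark}

\section{Non-arithmetic points}\label{section: non-arithmetic}

In this section we prove Theorem~\ref{thm: main} (ii), which also completes the proof of (iii). Let $\tau$ be a non-arithmetic point. By \eqref{eq: Serre},
\begin{equation}\label{eq: polynomial}
c_n(f,\tau)=\sum_{j=0}^nB_j(n)\,P^*(\tau)^j\,f^{[n-j]}(\tau).
\end{equation}
All the integers $B_j(n)$ with $0\le j\le n$ are positive.

\subsection{Algebraic $j$--invariant}
Choose $\Omega$ so that $E_4(\tau)/\Omega^4$ and $E_6(\tau)/\Omega^6$ are algebraic. Then $t=P^*(\tau)/\Omega^2$ is transcendental. After division by $\Omega^{k+2n}$, the right side of \eqref{eq: polynomial} is a polynomial in $t$ with algebraic coefficients. So $c_n(f,\tau)=0$ forces $f^{[i]}(\tau)=0$ for all $i\le n$. By \eqref{eq: Serre} this means that $n$ is less than the order of vanishing of $f$ at $\tau$. Hence $\cZ(f,\tau)$ is finite.

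\subsection{Transcendental $j$--invariant}
Let $\mathcal F$ be the field of modular functions with algebraic Fourier coefficients for a principal congruence subgroup fixing $f$. It is a finite extension of $\Qbar(j)$, so evaluation at $\tau$ embeds it in $\CC$. Put $e=E_6/E_4$. The numbers $e(\tau)$ and $f(\tau)$ are finite and non-zero. Equation \eqref{eq: polynomial} shows that $n\in\cZ(f,\tau)$ exactly when $\sigma=P^*(\tau)/e(\tau)$ is a root of
\[
Q_n(T):=\sum_{j=0}^nB_j(n)\,\frac{f^{[n-j]}}{f\,e^{n-j}}\,T^j\ \in\ \mathcal F[T].
\]

We may assume that $\cZ(f,\tau)$ is not empty. Then $\sigma$ is algebraic over $\mathcal F$, and its minimal polynomial divides $Q_n$ for every $n\in\cZ(f,\tau)$. By $q$--expansion, $\mathcal F$ embeds in the algebraically closed field of formal Puiseux series in $q$ over $\Qbar$. Let $\sigma'$ be a root of the minimal polynomial in that field, and put $s=e\sigma'-P$. Since $\Phi_{e\sigma'}=\Phi_s\Phi_P$, we get
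\begin{equation}\label{eq: Puiseux}
\sum_{j=0}^nB_j(n)\,s^j\,D^{n-j}f=0\qquad\text{for all }n\in\cZ(f,\tau).
\end{equation}
The series $s$ does not depend on $n$. Let $aq^\nu$ be the leading term of $f$. There are three cases.

\emph{Case $\ord s<0$.} The term $j=n$ of \eqref{eq: Puiseux} has strictly smaller order than all others. So the equation has no solution $n$.

\emph{Case $\ord s\ge0$ and $\nu>0$.} Let $s_0$ be the constant term of $s$. The coefficient of $q^\nu$ in \eqref{eq: Puiseux} gives
\[
\sum_{j=0}^nB_j(n)\,(s_0/\nu)^j=0 .
\]
By Lemma~\ref{lemma: Laguerre} this holds for only finitely many $n$.

\emph{Case $\ord s\ge0$ and $\nu=0$.} Let $\nu'>0$ be the order of $f-a$. Equation \eqref{eq: Puiseux} reads
\[
B_n(n)\,a\,s^n=-\sum_{j=0}^nB_j(n)\,s^j\,D^{n-j}(f-a).
\]
The right side has positive order, so $\ord s>0$. Then the term $j=0$ dominates, and the right side has order exactly $\nu'$. Thus $n\cdot\ord s=\nu'$, which holds for at most one $n$.

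In every case $\cZ(f,\tau)$ is finite. This finishes the proof of Theorem~\ref{thm: main}. \qed

\appendix

\section{Common roots of Laguerre polynomials}\label{section: appendix}

For $u\neq0$ the sum below equals $n!\,u^nL_n^{(k-1)}(-1/u)$, where $L_n^{(k-1)}$ is the generalized Laguerre polynomial.

\begin{lemma}\label{lemma: Laguerre}
For every $u\in\Qbar$ the sequence $\ell_n:=\sum_{j=0}^nB_j(n)u^j$ has finitely many zeros.
\end{lemma}

\begin{proof}
Choose an integer $d\ge1$ such that $du$ is an algebraic integer. We have $B_0(n)=1$, and $n$ divides $B_j(n)$ for $j\ge1$. So if a prime divides $n$ but not $d$, then $\ell_n$ is congruent to $1$ modulo that prime. Hence all prime factors of a zero $n$ divide $d$. In particular the zeros contain no infinite arithmetic progression.

Take a prime $p\ge5$ not dividing $d$ and embed $\Qbar$ in $\CC_p$. By Lemma~\ref{lemma: transform}, applied to the constant sequence $b_i=1$, the sequence $(\ell_n)$ is analytic. None of its power series is zero, so by (A3) it has finitely many zeros.
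\end{proof}

\begin{thebibliography}{BGKT}

\bibitem[BGKT]{BGKT} R.~Benedetto, D.~Ghioca, P.~Kurlberg, T.~Tucker, \emph{A gap principle for dynamics}, Compos. Math. 146 (2010).

\bibitem[BDP]{BDP} M.~Bertolini, H.~Darmon, K.~Prasanna, \emph{Generalized Heegner cycles and $p$--adic Rankin $L$--series}, Duke Math. J. 162 (2013).

\bibitem[C]{C} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. 148 (2002).

\bibitem[DG]{DG} B.~Datskovsky, P.~Guerzhoy, \emph{$p$--adic interpolation of Taylor coefficients of modular forms}, Math. Ann. 340 (2008).

\bibitem[DS]{DS} P.~Deligne, J.-P.~Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[Go]{Go} F.~Gouv\^ea, \emph{Arithmetic of $p$--adic modular forms}, Lecture Notes in Math. 1304, Springer, 1988.

\bibitem[Gr]{Gr} R.~Greenberg, \emph{On the Birch and Swinnerton-Dyer conjecture}, Invent. Math. 72 (1983).

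\bibitem[GMR]{GMR} P.~Guerzhoy, M.~Mertens, L.~Rolen, \emph{Periodicities for Taylor coefficients of half-integral weight modular forms}, Pacific J. Math. 307 (2020).

\bibitem[Hi]{Hi} H.~Hida, \emph{The Iwasawa $\mu$--invariant of $p$--adic Hecke $L$--functions}, Ann. of Math. 172 (2010).

\bibitem[Hs]{Hs} M.-L.~Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$--functions}, Doc. Math. 19 (2014).

\bibitem[K]{K} N.~Katz, \emph{$p$--adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976).

\bibitem[LS]{LS} H.~Larson, G.~Smith, \emph{Congruence properties of Taylor coefficients of modular forms}, Int. J. Number Theory 10 (2014).

\bibitem[L]{L} C.~Lech, \emph{A note on recurring series}, Ark. Mat. 2 (1953).

\bibitem[OR]{OR} C.~O'Sullivan, M.~Risager, \emph{Non-vanishing of Taylor coefficients and Poincar\'e series}, Ramanujan J. 30 (2013).

\bibitem[R]{R} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

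\bibitem[RVZ]{RVZ} F.~Rodriguez Villegas, D.~Zagier, \emph{Square roots of central values of Hecke $L$--series}, in: Advances in Number Theory, Oxford Univ. Press, 1993.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Abelian $\ell$--adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Sh]{Sh} G.~Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton Univ. Press, 1971.

\bibitem[V]{V} V.~Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. 148 (2002).

\bibitem[Z]{Z} D.~Zagier, \emph{Elliptic modular forms and their applications}, in: The 1-2-3 of modular forms, Springer, 2008.

\end{thebibliography}

\end{document}
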